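\documentclass[reqno]{amsart}
\usepackage[margin=2.3cm]{geometry}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\bn}{\mathbf n}
\newcommand{\Ob}{\overline\Omega}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spt}{spt}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\title[Stable free boundary Allen--Cahn solutions]{The stable De Giorgi conjecture for the free boundary Allen--Cahn problem up to dimension five}
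\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Chan, Fern\'andez-Real, Figalli and Serra showed that global classical stable solutions of the free boundary Allen--Cahn problem in $\R^3$ are one-dimensional. We prove this in $\R^4$ and $\R^5$, with no hypothesis on the energy, and deduce De Giorgi's conjecture for monotone solutions up to dimension six. In dimensions six and seven we classify the stable solutions whose energy grows like the area of a hypersurface. The proofs rest on two devices: an explicit function of $\nabla u$ that gives a truncated tilt inequality in every dimension, and a hypersurface inside the transition region that minimizes area weighted by a positive Jacobi field.
\end{abstract}

\maketitle

\section{Introduction}

Energies of Allen--Cahn type describe a thin layer between two phases, and on large scales they behave like the area of that layer. Rigidity theorems for minimal hypersurfaces should therefore have counterparts for their critical points. This paper concerns stable critical points in the model where the layer has sharp edges.

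\subsection{The free boundary Allen--Cahn problem}
The energy $\int |\nabla u|^2+\mathbf 1_{\{|u|<1\}}$, for $u:\R^n\to[-1,1]$, belongs to the family studied by Caffarelli and C\'ordoba \cite{CC}. Its critical points solve
\begin{equation}\label{eq:main}
\Delta u=0\quad\text{in }\{|u|<1\},\qquad |\nabla u|=1\quad\text{on }\partial\{|u|<1\}.
\end{equation}
Near a free boundary point, $1+u$ or $1-u$ solves the one-phase Bernoulli problem. The stable De Giorgi conjecture for \eqref{eq:main} predicts that global stable solutions are one-dimensional when $n\le7$. In $\R^8$ there are nonflat minimizers \cite{LWW}.

\subsection{Recent progress}
Three neighbouring questions have now been answered. The stable Bernstein theorem holds up to $\R^7$ \cite{CL,CLMS,Maz,HLW}. Global classical stable solutions of the Bernoulli problem are one-dimensional for $n=3$ \cite{CFFS}, $n=4$ \cite{FRS} and $n=5,6$ \cite{LZ}; the last result uses the classification of cones in \cite{OAI1}. For the equation $\Delta u=u^3-u$, stable solutions were classified for $n=3$ in \cite{CFFFS,L1}, under an energy bound in \cite{FSS,L2}, and for all $n\le7$ in \cite{OAI2}.

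For \eqref{eq:main} itself, the best result we know of is still that of Chan, Fern\'andez-Real, Figalli and Serra \cite[Theorem 1.1 and Corollary 1.2]{CFFS}. It covers stable solutions in $\R^3$ and monotone solutions in $\R^4$.

\subsection{Stacks of layers}
The proof in \cite{OAI2} shows that stability forces the energy in $B_R$ to be $O(R^{n-1})$. For \eqref{eq:main} this is false. Different layers do not interact, so any family of parallel slabs of width two with disjoint closures gives a stable solution, and its energy can be of order $R^n$. What has to be excluded is a stack of unboundedly many layers, joined to one another in regions of unit size where nothing resembles a minimal hypersurface.

\subsection{Contributions of the paper}
Classical and stable solutions are understood as in \cite{CFFS}; see Section \ref{sec:prelim}.

\begin{thm}\label{thm:main}
For $2\le n\le5$, every classical stable solution of \eqref{eq:main} in $\R^n$ depends on one Euclidean variable only, and is affine on each component of $\{|u|<1\}$.
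\end{thm}

\begin{cor}\label{cor:mono}
For $2\le n\le6$, the same conclusion holds for every classical solution of \eqref{eq:main} in $\R^n$ with $\partial_nu>0$ in $\{|u|<1\}$.
\end{cor}

With an energy bound we reach the whole conjectured range.

\begin{thm}\label{thm:energy}
For $2\le n\le7$, the same conclusion holds for every classical stable solution of \eqref{eq:main} in $\R^n$ such that each component $\Omega$ of $\{|u|<1\}$ satisfies
\begin{equation}\label{eq:growth}
\liminf_{R\to\infty}R^{1-n}|\Omega\cap B_R|<\infty .
\end{equation}
\end{thm}

\begin{remark}
\emph{(i) What remains open.} We do not remove \eqref{eq:growth} for $n=6,7$. The constants in Lemma \ref{lem:bochner} and Proposition \ref{prop:area} work for hypersurfaces of dimension four, but not five.

\emph{(ii) Recent inputs.} Theorem \ref{thm:main} and Corollary \ref{cor:mono} use the Hessian estimate for the Bernoulli problem from the preprints \cite{FRS,LZ}, stated below as Theorem \ref{thm:LZ}. For stable solutions in $\R^4$, \cite{FRS} suffices. Theorem \ref{thm:energy} uses no such estimate, and none is available for $n=7$.
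\end{remark}

\subsection{Structure of the paper}
Section \ref{sec:overview} describes the argument. Sections \ref{sec:prelim} and \ref{sec:tilt} contain the tools common to both theorems, and Section \ref{sec:energy} proves Theorem \ref{thm:energy}. Sections \ref{sec:limits}--\ref{sec:blow} prepare the proofs of Theorem \ref{thm:main} and Corollary \ref{cor:mono}, which are completed in Section \ref{sec:end}.

\section{Overview of the proofs}\label{sec:overview}

\subsection{The tilt inequality: Sections \ref{sec:tilt}--\ref{sec:limits}}
Given a unit vector $e$, we construct a function $F$, negative at $\pm e$, such that $F(\nabla u)$ is a subsolution of the linearized problem, strictly so on the boundary. Stability then gives a Caccioppoli inequality for $F(\nabla u)_+$, with no assumption on the local geometry. It plays the role of Schoen's inequality \cite{SS} in the truncated form used by Bellettini \cite{Bel}. Related tilt functions for minimal hypersurfaces appear in \cite{WZ}, and untruncated projections of $\nabla u$ are used as test functions in \cite{FSS,LZ}.

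Under \eqref{eq:growth}, a De Giorgi iteration as in \cite{Bel} gives a sheeting theorem. Theorem \ref{thm:energy} then follows along the lines of \cite{SS,TW}. Without \eqref{eq:growth}, the inequality reduces the classification to one statement: \emph{all the large, nearly flat pieces of the transition region have the same normal direction.}

\subsection{The weighted minimal hypersurface: Sections \ref{sec:sigma}--\ref{sec:blow}}
We prove that statement for $n=5$ in four steps.
\begin{enumerate}
\item Stability provides a positive Jacobi field $\psi$, and the free boundary is minimal for the area weighted by $\psi$. In the spirit of the Schoen--Yau descent \cite{SY}, we minimize this area among hypersurfaces separating the two phases. The minimizer satisfies $\int|A|^2\zeta^2\le\frac43\int|\nabla\zeta|^2$, also where it is far from minimal.
\item Each of its components has Euclidean area growth, however many components there are. Here we adapt the $\mu$-bubble argument of Chodosh--Li \cite{CL23} and Chodosh--Li--Minter--Stryker \cite{CLMS} to hypersurfaces of arbitrary mean curvature.
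\item A quantitative form of the Bochner argument of Cao--Shen--Zhu \cite{CSZ} excludes multiplicity and junctions. Hence each component blows down to a single hyperplane.
\item A mean value identity for affine functions, in the spirit of \cite{DGS}, shows that this hyperplane does not rotate with the scale. Disjoint components then share one direction.
\end{enumerate}

\subsection{Notation}
We set $m=n-1$. Euclidean balls are denoted by $B_r$, intrinsic balls in $\Ob$ by $\cB_r$, and geodesic balls in a hypersurface by $D_r$. The symbol $|U|$ is the measure of $U$ in its natural dimension. Test functions are Lipschitz and compactly supported, and need not vanish on $\partial\Omega$. Adding dummy variables preserves all our hypotheses, so we assume $n\ge3$.

\section{Preliminaries}\label{sec:prelim}

\subsection{The notion of solution}
A continuous $u:\R^n\to[-1,1]$ is a \emph{classical solution} if $\{|u|<1\}$ is locally a smooth domain lying on one side of its boundary, $u$ is smooth up to that boundary, and \eqref{eq:main} holds. It is \emph{stable} if the second inner variation of the energy is nonnegative.

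Fix a component $\Omega$ of $\{|u|<1\}$. We assume $\partial\Omega\ne\emptyset$, since otherwise $u$ is constant. We call $(\Omega,u)$ a \emph{slab} if $D^2u\equiv0$ in $\Omega$. In that case $u=e\cdot x-b$ and $\Omega=\{|e\cdot x-b|<1\}$ for a unit vector $e$. Disjoint slabs are parallel, so our task is always to show that $(\Omega,u)$ is a slab.

Let $\nu$ be the inner normal of $\Omega$ and $H=\Div_{\partial\Omega}\nu$. Modica's inequality \cite[Section 10]{CFFS} and differentiation of the boundary conditions give
\begin{equation}\label{eq:basic}
|\nabla u|\le1\quad\text{in }\Omega,\qquad \partial_\nu\nabla u=-H\nabla u\quad\text{on }\partial\Omega.
\end{equation}
The function $1-|\nabla u|^2\ge0$ has Laplacian $-2|D^2u|^2$ and normal derivative $2H$. So $H\ge0$, and by Hopf's lemma $H$ vanishes somewhere only if $(\Omega,u)$ is a slab.

Stability takes the form (see \cite{CJK} and \cite[Appendix A]{CFFS})
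\begin{equation}\label{eq:stab}
\int_{\partial\Omega}H\zeta^2\le\int_\Omega|\nabla\zeta|^2 .
\end{equation}
Testing with $|\nabla u|\zeta$ gives the Sternberg--Zumbrun inequality
\begin{equation}\label{eq:SZ}
\frac1n\int_\Omega|D^2u|^2\zeta^2\le\int_\Omega\big(|D^2u|^2-|\nabla|\nabla u||^2\big)\zeta^2\le\int_\Omega|\nabla u|^2|\nabla\zeta|^2 .
\end{equation}
The first inequality holds because $|Qp|^2\le\frac{n-1}n|Q|^2|p|^2$ for symmetric trace-free matrices $Q$.

\begin{lem}\label{lem:liouville}
If $|\partial_eu|\ge\frac12$ in $\Omega$ for a unit vector $e$, then $(\Omega,u)$ is a slab.
\end{lem}

\begin{proof}
Take $e=e_n$. The map $x\mapsto(x',u(x))$ from $\Ob$ to $\R^m\times[-1,1]$ is a local diffeomorphism, preserves the boundary, and has uniformly invertible differential. By path lifting it is a covering, and hence a bi-Lipschitz diffeomorphism.

The bounded function $\sigma=u_i/u_n$ solves $\Div(u_n^2\nabla\sigma)=0$, and $\partial_\nu\sigma=0$ by \eqref{eq:basic}. After changing variables and reflecting repeatedly, it becomes a bounded entire solution of a uniformly elliptic equation in divergence form. By the De Giorgi--Nash theorem it is constant. Thus $\nabla u$ has constant direction, and the harmonic function $u$ is affine.
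\end{proof}

\subsection{A localized monotonicity formula}
Set $\cE=1+|\nabla u|^2$ and $T=\cE\,\mathrm{Id}-2\nabla u\otimes\nabla u$. Then $\Div T=0$ in $\Omega$ and $T\nu=0$ on $\partial\Omega$. Together with \eqref{eq:basic}, this gives, for every test vector field $X$,
\begin{equation}\label{eq:T}
\int_\Omega T:DX=0,\qquad 0\le T\le\cE\,\mathrm{Id},\qquad \tr T\ge m\cE .
\end{equation}
Fix a smooth nonincreasing $\varphi$, equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. For a locally Lipschitz $\chi\ge0$ on $\Ob$ and an affine function $g$, put
\[
I_\chi(x,s;g)=s^{-m}\int_\Omega\chi\,\cE\,g\,\varphi(|y-x|/s)\,dy,\qquad I_\chi(x,s)=I_\chi(x,s;1).
\]

\begin{lem}\label{lem:mono}
If $g\ge0$ on $\spt\chi\cap B_s(x)$, then
\[
\partial_sI_\chi(x,s;g)\ge-Cs^{-m}\int_{\Omega\cap B_s(x)}(g+s|\nabla g|)\,|\nabla\chi| .
\]
\end{lem}

\begin{proof}
Let $x=0$ and use in \eqref{eq:T} the field
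$X=\chi\big(g\,\varphi(|y|/s)\,y+\nabla g\int_{|y|}^\infty t\varphi(t/s)\,dt\big)$.
The two terms containing $Ty\cdot\nabla g$ cancel. The other terms without $\nabla\chi$ are at least $\chi g\cE\,(m\varphi+\frac{|y|}s\varphi')$, whose integral is $-s^{m+1}\partial_sI_\chi$. The terms with $\nabla\chi$ are bounded by $C(sg+s^2|\nabla g|)|\nabla\chi|$.
\end{proof}

\subsection{Dimension reduction}
The following standard argument will be used twice. We refer to \cite{All,Simon} for the theory of varifolds.

\begin{lem}\label{lem:cones}
Let $\cV$ be a family of stationary rectifiable $m$-varifolds in $\R^{m+1}$, closed under translations, dilations and limits, whose area ratios at points of the support lie between two positive constants. Suppose that every $V\in\cV$ has these properties.
\begin{enumerate}
\item[(a)] Near a point where some tangent cone is a multiple of a hyperplane, $V$ is a smooth embedded hypersurface with constant multiplicity.
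\item[(b)] On the regular part of $V$ one has $\lambda\int|A|^2\zeta^2\le\int|\nabla\zeta|^2$.
\item[(c)] If $V$ consists of finitely many half-hyperplanes with a common edge, it is a multiple of a hyperplane.
\end{enumerate}
If $\lambda=1$ and $m\le6$, or if $\lambda=\frac34$ and $m=4$, then every cone in $\cV$ is a multiple of a hyperplane.
\end{lem}

\begin{proof}
Otherwise choose a nonplanar cone $C_0\times\R^{m-d}\in\cV$ with $d$ minimal. Tangent cones at points outside $\{0\}\times\R^{m-d}$ split off one more line, so they are planar. By (a), the link of $C_0$ is a smooth closed embedded minimal hypersurface of $\mathbb S^d$. By (c), $d\ge2$. Two equators always meet, so some component $\Gamma$ of the link is not totally geodesic. In particular $d\ge3$.

On $\Gamma$ let $f=(|A|^2+\eps)^{1/2}$. Simons' identity \cite{Simons} and the refined Kato inequality give
$f\Delta f\ge\frac2{d-1}|\nabla f|^2+(d-1)|A|^2-|A|^4$.
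Since $1-\lambda\le\frac2{d-1}$, it follows that
\[
\Delta f^\lambda+\lambda|A|^2f^\lambda\ge\lambda(d-1)|A|^2f^{\lambda-2}.
\]
Multiply by $f^\lambda$, integrate and let $\eps\to0$. This shows that the first eigenvalue of $-\Delta-\lambda|A|^2$ on $\Gamma$ is at most $-\lambda(d-1)$. By (b) and separation of variables it is at least $-(d-2)^2/4$. But $\lambda(d-1)>(d-2)^2/4$ in both cases of the statement.
\end{proof}

\section{A truncated tilt inequality}\label{sec:tilt}

\begin{defn}
A continuous $F:\overline B_1\to\R$, smooth near $\{F\ge0\}$, is \emph{admissible} if for some $\theta>0$ the following hold on $\{F>0\}$:
\[
\tr\big(D^2F(p)\,Q^2\big)\ge0\ \text{ for all symmetric trace-free }Q,\qquad F(p)-p\cdot\nabla F(p)\ge\theta\ \text{ if }|p|=1.
\]
\end{defn}

\begin{lem}\label{lem:cacc}
If $F$ is admissible and $f=F(\nabla u)$, then for all test functions $\eta$,
\[
\int_\Omega|\nabla(f_+\eta)|^2\le \Lambda\int_\Omega f_+^2|\nabla\eta|^2,\qquad \Lambda=\max\{1,\theta^{-1}\max F\}.
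\]
\end{lem}

\begin{proof}
Where $f>0$ we have $\Delta f=\tr(D^2F\,(D^2u)^2)\ge0$. At boundary points where $f>0$, \eqref{eq:basic} gives $-\partial_\nu f\le H(f-\theta)\le(1-\Lambda^{-1})Hf$. Hence
\[
\int_\Omega|\nabla(f_+\eta)|^2=\int_\Omega f_+^2|\nabla\eta|^2+\int_\Omega\nabla f\cdot\nabla(f_+\eta^2)
\le\int_\Omega f_+^2|\nabla\eta|^2+(1-\Lambda^{-1})\int_{\partial\Omega}Hf_+^2\eta^2 .
\]
Apply \eqref{eq:stab} to the last term and absorb it.
\end{proof}

The matrix inequality after \eqref{eq:SZ} gives a first admissible function, negative at the origin:
\begin{equation}\label{eq:F0}
F_0(p)=|p|^{\frac{n-2}{n-1}}-\tfrac1{2(n-1)} .
\end{equation}
The important example is the next one. Given a unit vector $e$, write $t=p\cdot e$, $s=|p-te|$ and $z=t+is$, and define
\[
G=9-12\operatorname{Re}z^2-\operatorname{Re}z^4+\tfrac12(|z|^2+3),\qquad F_{e,\delta}=\sqrt{s^2+\delta^2}+\delta G .
\]
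Since $G$ is even in $s$, it is a polynomial in $p$.

\begin{prop}\label{prop:F}
There is $\delta_0(n)>0$ such that the following hold for $0<\delta\le\delta_0$.
\begin{enumerate}
\item[(i)] For $0\le k\le\delta/2$, the function $F_{e,\delta}-k$ is admissible with $\theta=\delta/2$.
\item[(ii)] $F_{e,\delta}(\pm e)=-\delta$.
\item[(iii)] If $|p|\le1$ and $F_{e,\delta}(p)\le\delta$, then $|t|\ge\frac12$ and $s\le C(n)\delta$.
\end{enumerate}
\end{prop}

\begin{proof}
For $z=\cos\alpha+i\sin\alpha$ we have
\[
G-p\cdot\nabla G=10+12\cos2\alpha+3\cos4\alpha=1+6(1+\cos2\alpha)^2\ge1 .
\]
The square root contributes $\delta^2/\sqrt{s^2+\delta^2}>0$. This proves the boundary condition in (i).

For the interior condition, fix $p$ and an orthonormal basis with $e_n=e$ and $p=se_1+te_n$. Let $P$ be the projection onto the span of $e_2,\dots,e_{n-1}$. The Hessian of $\sqrt{s^2+\delta^2}$ is at least $P/\sqrt2$. Write $Q=Q_0+Q_1$, where $Q_0$ is the trace-free part of the $2\times2$ block of $Q$ in the plane of $e_1,e_n$. As $\tr Q=0$,
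\[
|Q_1|^2\le C\sum_{i=2}^{n-1}|Qe_i|^2=C\tr(PQ^2).
\]
Moreover $Q_0^2=\frac12|Q_0|^2(\mathrm{Id}-P)$, and $G_{ss}+G_{tt}=2$. Therefore
\[
\tr(D^2G\,Q^2)\ge|Q_0|^2-C|Q_0||Q_1|-C|Q_1|^2\ge-C\tr(PQ^2),
\]
and (i) follows for small $\delta$.

On $\{s=0\}$ we have $G=\frac{21}2-\frac{23}2t^2-t^4$. This gives (ii). It also gives $F_{e,\delta}\ge s+\delta(7-Cs)\ge7\delta$ for $|t|\le\frac12$. Together with $F_{e,\delta}\ge s-C\delta$, this proves (iii).
\end{proof}

\section{Solutions with bounded energy density}\label{sec:energy}

In this section $\Omega$ satisfies \eqref{eq:growth}, and constants may depend on the lower limit there. Lemma \ref{lem:mono} with $\chi=g=1$ and \eqref{eq:SZ} give, for all $x$ and $r$,
\begin{equation}\label{eq:upper}
|\Omega\cap B_r(x)|\le Cr^m,\qquad\int_{\Omega\cap B_r(x)}|D^2u|^2\le Cr^{m-2}.
\end{equation}

\subsection{Sheeting}

\begin{lem}\label{lem:FK}
For $x\in\Ob$ and $r\ge1$ we have $|\Omega\cap B_r(x)|\ge cr^m$. Moreover, if $\phi\ge0$ is a test function and $Z=\{\phi>0\}\cap\Omega$, then
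\[
\int_\Omega\phi\le C\big(|Z|^{1/n}+|Z|^{1/m}\big)\int_\Omega|\nabla\phi| .
\]
\end{lem}

\begin{proof}
We have $\int_{\partial\Omega}\phi=\int_\Omega\Div(\phi u\nabla u)\le\int_\Omega(\phi+|\nabla\phi|)$. So the Sobolev inequality for $\phi\mathbf 1_\Omega\in BV(\R^n)$ gives
\begin{equation}\label{eq:locsob}
\|\phi\|_{L^{n/m}(\Omega)}\le C\int_\Omega(\phi+|\nabla\phi|).
\end{equation}
This proves the second assertion when $|Z|$ is small. The usual differential inequality for $r\mapsto|\Omega\cap B_r(x)|$ then gives $|\Omega\cap B_{1/2}(x)|\ge c$, and Lemma \ref{lem:mono} gives the first assertion.

In general, cover $\R^n$ by balls $B_1(x_i)$ whose doubles have bounded overlap. If $\eps$ is small, a localization of \eqref{eq:locsob} shows that the balls with $|Z\cap B_1(x_i)|\le\eps$ contribute at most $\frac12\int(\phi+|\nabla\phi|)$ to $\int\phi$. For the other balls, integrate Lemma \ref{lem:mono} with $\chi=\phi$ from $s=2$ to $\infty$:
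\[
\int_{\Omega\cap B_1(x_i)}\phi\le C\int_\Omega|\nabla\phi(y)|\,(1+|x_i-y|)^{1-m}dy .
\]
By \eqref{eq:upper}, the sum of these kernels is at most $C\int_Z|x-y|^{1-m}dx\le C|Z|^{1/m}$. Thus $\int\phi\le C(1+|Z|^{1/m})\int|\nabla\phi|$, which settles the remaining case.
\end{proof}

\begin{prop}\label{prop:sheet}
For each $\delta\in(0,\delta_0]$ there is $\eps>0$ with the following property. If $r\ge1$ and $\int_{\Omega\cap B_r(x)}F_{e,\delta}(\nabla u)_+^2\le\eps r^m$, then $|\partial_eu|\ge\frac12$ and $|\nabla u-(\partial_eu)e|\le C\delta$ in $\Omega\cap B_{r/2}(x)$.
\end{prop}

\begin{proof}
Let $f=F_{e,\delta}(\nabla u)$, $k_i=\frac\delta2(1-2^{-i})$, $r_i=\frac r2(1+2^{-i})$, and $a_i=r^{-m}\int_{\Omega\cap B_{r_i}(x)}(f-k_i)_+^2$. Put $\phi=(f-k_{i+1})_+\eta$, where $\eta$ cuts off between $B_{r_{i+1}}(x)$ and $B_{r_i}(x)$. The set $Z=\{\phi>0\}$ satisfies $|Z|\le C_\delta4^ia_ir^m$. By \eqref{eq:upper}, $|Z|^{1/n}+|Z|^{1/m}\le Cr(|Z|/r^m)^{1/n}$. Lemma \ref{lem:FK} applied to $\phi^2$, followed by Lemma \ref{lem:cacc}, gives
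\[
a_{i+1}\le Cr^{2-m}(|Z|/r^m)^{2/n}\int_\Omega|\nabla\phi|^2\le C_\delta16^i\,a_i^{1+2/n}.
\]
Hence $a_i\to0$ if $a_0$ is small. So $f\le\delta/2$ in $\Omega\cap B_{r/2}(x)$, and Proposition \ref{prop:F}(iii) applies.
\end{proof}

\subsection{Proof of Theorem \ref{thm:energy}}
Let $\cV$ consist of all limits, with $r_j\to\infty$, of the varifolds
\[
V_j(\phi)=r_j^{-m}\int_\Omega\phi\big((x-x_j)/r_j,\nabla u(x)^\perp\big)\,dx .
\]
The function $w=1-|\nabla u|^2$ vanishes on $\partial\Omega$. The Sobolev inequality in $\R^n$, H\"older's inequality and \eqref{eq:upper} give $\int_{\Omega\cap B_r}w^2\le Cr^{m-2/n}$. Thus $|\nabla u|\to1$ in measure along the rescalings, and \eqref{eq:T} shows that the limits are stationary. By Lemma \ref{lem:FK} the supports converge and the densities are bounded below. So the limits are rectifiable by Allard's theorem. We check the hypotheses of Lemma \ref{lem:cones} with $\lambda=1$.

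\medskip\noindent{\bf Step 1: property (a).}
Suppose that a tangent cone of $V=\lim V_j$ at $0$ is a multiple of $e_n^\perp$. The function $(F_{e_n,\delta})_+$ vanishes near $\pm e_n$. So there is $\sigma>0$ such that Proposition \ref{prop:sheet} applies in $B_{\sigma r_j}(x_j)$ for all large $j$.

Lift paths through $(x',u)$ as in Lemma \ref{lem:liouville}. In a smaller concentric ball, $\Omega$ is then covered by disjoint strips, each lying between two uniformly Lipschitz graphs at vertical distance at most $4$. Their number is bounded by \eqref{eq:upper}. Identity \eqref{eq:T} holds on each strip separately, so each converges to a stationary varifold on a Lipschitz graph. Since $\int|u_n|\,dx_n=2$ across a strip, this varifold has positive density, is rectifiable, and has multiplicity $2$. The limit graphs therefore solve the minimal surface equation weakly, and are smooth. They are ordered, so any two are disjoint or equal.

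\medskip\noindent{\bf Step 2: property (b).}
Near the regular part we have $|\nabla u|\ge\frac12$ for large $j$. There the matrix $N=\nabla u\otimes\nabla u/|\nabla u|^2$ satisfies $|\nabla u|^2|\nabla N|^2=2(|D^2u|^2-|\nabla|\nabla u||^2)$. Denote also by $N$ the normal projection of $V$, so that $|\nabla^VN|^2=2|A|^2$. In rescaled variables, \eqref{eq:T} gives
\[
\int\phi\,T\nabla N_{ab}\,d\|V_j\|=-\int N_{ab}\,T\nabla\phi\,d\|V_j\|\longrightarrow-2\int N_{ab}\nabla^V\phi\,d\|V\|=2\int\phi\,\nabla^VN_{ab}\,d\|V\| .
\]
Since $\nabla N$ is bounded in $L^2$ and $|\nabla u|\to1$ in measure, $\frac12|\nabla u|\,T\nabla N$ converges weakly to $\nabla^VN$. Now use $0\le\frac12T\le\mathrm{Id}$, lower semicontinuity, and \eqref{eq:SZ} with a test function whose normal derivative vanishes on $\spt V$. This gives (b).

\medskip\noindent{\bf Step 3: property (c).}
Write $x=(y,z)\in\R^2\times\R^{n-2}$. Suppose that $V$ is the product of $\R^{n-2}$ with finitely many rays, two of which are not collinear. Take a convex polygon $P$ around $0$ whose boundary meets every ray orthogonally, and fix $\sigma>0$.

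For almost every $(t,z)$ with $|t|<1$ and $|z|<r_j$, the set $\{y:x_j+(y,z)\in\Omega,\ u=t\}$ is a smooth properly embedded curve on which $\nabla_yu\ne0$. Orient it by rotating $\nabla_yu$. Apply Step 1 with small $\delta$. For large $j$ the curve crosses $\partial(\sigma r_jP)$ only near the rays, at least once near each, and almost in the direction of the ray. At the crossings $|\nabla_yu|\ge\frac12$.

The arcs inside $\sigma r_jP$ are disjoint, so they cannot all join opposite rays. Along one of them $\nabla u$ therefore changes by at least $c>0$, independently of $\sigma$. The map $(u,z)$ has Jacobian at most one. So the coarea formula, Cauchy--Schwarz and \eqref{eq:upper} give
\[
c\,r_j^{n-2}\le\int_{\Omega\cap(x_j+\sigma r_jP\times B_{r_j})}|D^2u|\le C(\sigma r_j^m)^{1/2}(r_j^{m-2})^{1/2}=C\sigma^{1/2}r_j^{n-2}.
\]
This is false for small $\sigma$. So the rays are collinear, and stationarity makes $V$ a multiple of a hyperplane.

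\medskip\noindent{\bf Step 4: conclusion.}
Take a limit with $x_j=0$, and then a tangent cone of it at infinity. By a diagonal argument this cone is itself a limit with $x_j=0$. By Lemma \ref{lem:cones} it is a multiple of a hyperplane $e^\perp$. Proposition \ref{prop:sheet} in the balls $B_{r_j}$ gives $|\partial_eu|\ge\frac12$ throughout $\Omega$, and Lemma \ref{lem:liouville} finishes the proof. \qed

\section{Translation limits}\label{sec:limits}

From now on $n\le6$, and \eqref{eq:growth} is not assumed. We use the following estimate. It is due to \cite{CFFS} for $n=3$, to \cite{FRS} for $n=4$, and to \cite[Corollary 1.3]{LZ} for $n=5,6$.

\begin{thm}\label{thm:LZ}
Let $n\le6$. If $v\ge0$ is a classical stable solution of the one-phase Bernoulli problem in $B_1\subset\R^n$ and $0\in\partial\{v>0\}$, then $|D^2v|\le C(n)$ in $B_{1/2}\cap\{v>0\}$.
\end{thm}

Apply it to $1\pm u$ near the free boundary. Higher regularity \cite[Section 3]{CFFS} and interior estimates give
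\begin{equation}\label{eq:bdd}
|D^ku|\le C_k\quad\text{in }\Ob,\qquad k\ge1 .
\end{equation}
As $|\nabla u|=1$ on $\partial\Omega$, the set $\Ob$ with its intrinsic distance is a manifold with boundary of bounded geometry. The proof of Theorem \ref{thm:main} will use only the pair $(\Omega,u)$, the equation, and \eqref{eq:basic}, \eqref{eq:stab}, \eqref{eq:bdd}.

Given $x_j\in\Ob$, a subsequence of $(\Ob-x_j,u(x_j+\cdot))$ converges smoothly on intrinsic balls about $0$. We call the connected limit $(\Omega_\infty,v)$ a \emph{translation limit}. If it has no boundary, then $\Omega_\infty=\R^n$ and $v$ is constant. Otherwise it is again a pair with all the properties above. Indeed, if two pieces of its boundary touched, their nonnegative mean curvatures would vanish at the contact point; the limit would then be a slab, which has no such point. We call a limit \emph{flat} if it is a constant or a slab. By analyticity, this is the case as soon as $D^2v$ vanishes on an open set.

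\begin{prop}\label{prop:criterion}
Let $F$ be admissible. If $F(\nabla v)<0$ for every flat translation limit $v$, then $F(\nabla u)\le0$ in $\Omega$.
\end{prop}

\begin{proof}
Let $x\in\Ob$ and let $L$ be large. Since $c\le|\cB_r(x)|\le Cr^n$ for $r\ge1$, some $r\in[\sqrt L,L/4]$ satisfies $|\cB_{4r}(x)|\le C|\cB_r(x)|$. By \eqref{eq:SZ} and averaging, there is $y\in\cB_L(x)$ with $\int_{\cB_1(y)}|D^2u|^2\le C/L$. As $L\to\infty$, such points produce flat limits.

Put $f=F(\nabla u)$. By the hypothesis and compactness, there are $L,\eps>0$ such that every $\cB_L(x)$ contains a point where $f\le-\eps$. Then $f_+$ vanishes on a ball of fixed radius about that point. Chaining local Poincar\'e inequalities and using Lemma \ref{lem:cacc}, we get
\[
\int_\Omega f_+^2\eta^2\le C\int_\Omega|\nabla(f_+\eta)|^2\le C\int_\Omega f_+^2|\nabla\eta|^2 .
\]
Since $f$ is bounded, we may take $\eta=\exp(-\kappa|x|)$. For small $\kappa$ this forces $f_+\equiv0$.
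\end{proof}

\begin{lem}\label{lem:novoid}
No translation limit is constant.
\end{lem}

\begin{proof}
Suppose that one is. Let $\omega=\min\{1,(2-4|\nabla u|)_+\}$ in $\Omega$, and $\omega=0$ elsewhere. This function is Lipschitz on $\R^n$. In a flat limit $|\nabla v|$ is $0$ or $1$, so by compactness $\int_{\cB_1(y)}|D^2u|^2\ge c$ whenever $0<\omega(y)<1$. By \eqref{eq:SZ}, the set $\{0<\omega<1\}$ has measure at most $CR^{n-2}$ in any ball $B_R(x)$ with $R\ge1$.

Let $a(x)$ be the mean of $\omega$ over $B_R(x)$. The Sobolev--Poincar\'e inequality gives
\[
\int_{B_R(x)}|\omega-a(x)|^{n/m}\le CR^{(n-2)n/m}=CR^{m-1/m}.
\]
For large $R$ it follows that $a$ never equals $\frac12$. It is continuous, and equals $1$ somewhere because a limit is constant. So $a>\frac12$ everywhere, and $|\{\omega=0\}\cap B_R(x)|\le CR^{m-1/m}$ for all $x$. This rules out slabs as limits.

Proposition \ref{prop:criterion} now applies to the function $F_0$ in \eqref{eq:F0}. Its conclusion contradicts $|\nabla u|=1$ on $\partial\Omega$.
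\end{proof}

\section{A weighted minimal hypersurface in the transition region}\label{sec:sigma}

In Sections \ref{sec:sigma}--\ref{sec:blow} we take $n=5$ and $m=4$.

\subsection{Construction}
We first recall a second variation formula. In a Riemannian manifold, let $S=\partial D$ be a stable critical point of $\int_{\partial D}e^\Phi-\int_Dhe^\Phi$. Let $\bn$ be its outer normal, $B$ its second fundamental form and $H_S=\Div_S\bn$. Then $H_S=h-\partial_\bn\Phi$, and
\[
\int_Se^\Phi\Big(|\nabla\phi|^2+\big(\nabla^2\Phi(\bn,\bn)-\partial_\bn h-|B|^2-\Ric(\bn,\bn)\big)\phi^2\Big)\ge0 .
\]
Substitute $\phi=\zeta e^{-\Phi/2}$ and $\nabla^2\Phi(\bn,\bn)=\Delta\Phi-\Delta_S\Phi-H_S\partial_\bn\Phi$, and integrate by parts. This gives
\begin{equation}\label{eq:second}
\int_S\big(|B|^2+\Ric(\bn,\bn)-\Delta\Phi+H_S\partial_\bn\Phi+\partial_\bn h\big)\zeta^2\le\int_S\big|\nabla\zeta+\tfrac12\zeta\nabla^S\Phi\big|^2 .
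\end{equation}

By \eqref{eq:SZ}, $\Omega$ is unbounded. By \eqref{eq:stab} and the exhaustion argument of \cite{FCS}, there is a smooth $\psi>0$ on $\Ob$ with
\[
\Delta\psi=0\quad\text{in }\Omega,\qquad\partial_\nu\psi+H\psi=0\quad\text{on }\partial\Omega .
\]
Harnack's inequality, Schauder estimates and \eqref{eq:bdd} bound all derivatives of $\log\psi$ of positive order. The boundary condition says exactly that $\partial\Omega$ is stationary for the weighted area $\int\psi\,d\mathcal H^4$.

\begin{prop}\label{prop:sigma}
There is a smooth, properly embedded, two-sided hypersurface $\Sigma\subset\Ob$ without boundary which separates $\{u=1\}$ from $\{u=-1\}$ and locally minimizes the weighted area among such hypersurfaces. It has uniform local area and $C^k$ bounds in the manifold $\Ob$. Let $A$ be its second fundamental form, $Y=\nabla^\Sigma\log\psi$ and $q=|A|^2+|Y|^2$. Then
\begin{equation}\label{eq:34}
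\int_\Sigma|A|^2\zeta^2\le\frac43\int_\Sigma|\nabla\zeta|^2,\qquad\int_\Sigma q\,\zeta^2\le4\int_\Sigma|\nabla\zeta|^2 .
\end{equation}
\end{prop}

\begin{proof}
Attach an abstract collar of uniform width to $\Ob$, and extend the metric and $\psi$. Consider the sets of locally finite perimeter that contain the collar over $\{u=1\}$ and avoid the collar over $\{u=-1\}$. Minimize the weighted perimeter in the members of a compact exhaustion, with fixed exterior data, and pass to the limit. Let $\Sigma$ be the boundary of the limit set.

The obstacles are uniformly smooth and uniformly separated. So the limit set almost minimizes perimeter with uniform constants, and in this dimension $\Sigma$ is uniformly $C^{1,\alpha}$ (see \cite[Part III]{Mag}). Near a contact point, $\Sigma$ is a graph solving an obstacle problem whose obstacle solves the Euler--Lagrange equation. It therefore solves the equation itself, and Schauder estimates apply.

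By the strong maximum principle, each component lies either in $\Omega$ or in $\partial\Omega$. In the second case, inward variations give \eqref{eq:second} for $\zeta\ge0$, and replacing $\zeta$ by $|\zeta|$ gives it in general.

Use \eqref{eq:second} with $h=0$ and $\Phi=\log\psi$. Since $-\Delta\Phi=|\nabla\Phi|^2$ and $H_\Sigma=-\partial_\bn\Phi$, it reads
\[
\int_\Sigma(|A|^2+|Y|^2)\zeta^2\le\int_\Sigma|\nabla\zeta+\tfrac12\zeta Y|^2 .
\]
The last integrand is at most $\frac43|\nabla\zeta|^2+\zeta^2|Y|^2$. It is also at most $2|\nabla\zeta|^2+\frac12\zeta^2|Y|^2$.
\end{proof}

The components of $\Sigma$ will be called \emph{sheets}. They are noncompact by \eqref{eq:34}. All constants below are independent of the sheet.

\subsection{Comparison with the transition region}
Along a translation limit we may assume that $\psi/\psi(x_j)$ and $\Sigma$ converge smoothly too, the latter with multiplicity one to a minimizer.

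\begin{lem}\label{lem:model}
\emph{(i)} If a translation limit is a slab, the limit of $\Sigma$ is a single hyperplane.

\emph{(ii)} If $x_j\in\Sigma$ and $\int_{D_1(x_j)}q\to0$, every translation limit along $x_j$ is a slab.
\end{lem}

\begin{proof}
(i) The limit of $\psi$ is positive and harmonic, with zero Neumann data. By reflection it is constant. The limit of $\Sigma$ is thus a nonempty minimal hypersurface. Comparison with a face of the slab bounds its area in $B_R$ by that of a flat disc plus $CR^3$. By the monotonicity formula it is a hyperplane.

(ii) In the limit, $Y=0$ and $\partial_\bn\log\psi=-H_\Sigma=0$ on a piece of a hyperplane. By unique continuation $\psi$ is constant. So $H=0$ on $\partial\Omega_\infty$, which is nonempty by Lemma \ref{lem:novoid}.
\end{proof}

Let $d$ be the intrinsic distance of $\Ob$. Let $\cX$ be the set of $x\in\Sigma$ for which some $y$ with $d(y,x)\le5$ has $d(y,D_{10}(x))>3$. A slab has width two, so Lemma \ref{lem:model} gives
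\begin{equation}\label{eq:bad}
\int_{D_1(x)}q\ge c\qquad\text{for }x\in\cX .
\end{equation}
For a closed subset $U$ of a sheet $M$, define on $\Ob$ the cutoff
\[
\chi_U=\min\{1,(5-d(\cdot,U))_+\}.
\]
If $4\le d(y,U)\le5$, a point of $U$ nearest to $y$ either belongs to $\cX$ or is within distance $10$ in $M$ of the relative boundary $\partial U$. Hence
\begin{equation}\label{eq:supp}
\nabla\chi_U=0\quad\text{a.e. outside the intrinsic $15$-neighbourhood of }(\cX\cap U)\cup\partial U .
\end{equation}
Cover $\cX\cap U$ using a maximal separated subset, and apply \eqref{eq:bad} and \eqref{eq:34}. This gives
\begin{equation}\label{eq:gradchi}
\int_{\Omega\cap B_s(x)}|\nabla\chi_U|\le Cs^{-2}|U\cap B_{2s}(x)|\qquad\text{if }s\ge20\text{ and }\partial U\cap B_{2s}(x)=\emptyset .
\end{equation}

\subsection{Analysis on a sheet}
The Michael--Simon inequality \cite{MS} and \eqref{eq:34} give, on each sheet $M$,
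\begin{equation}\label{eq:sob}
\|\zeta\|_{L^4(M)}^2\le C\int_M(|\nabla\zeta|^2+H_M^2\zeta^2)\le C\int_M|\nabla\zeta|^2 .
\end{equation}
We use two standard consequences of \eqref{eq:sob}, the second obtained by Stampacchia's iteration:
\begin{equation}\label{eq:sobcons}
|D_r(x)|\ge cr^4,\qquad\|\zeta\|_{L^\infty}\le C_p|\spt\zeta|^{\frac14-\frac1p}\|\nabla\zeta\|_{L^p}\quad(p>4).
\end{equation}

\begin{lem}\label{lem:bochner}
For a smooth closed $1$-form $\omega$ on $M$ and $\gamma\in\{1,\frac54\}$,
\[
\big\||\omega|^\gamma\eta\big\|_{L^4}^2\le C\int_M|\omega|^{2\gamma}|\nabla\eta|^2+|\omega|^{2\gamma-2}(\Div\omega)^2\eta^2 .
\]
\end{lem}

\begin{proof}
In terms of principal curvatures, an eigenvalue of the Ricci tensor has the form $\kappa_1(\kappa_2+\kappa_3+\kappa_4)\ge-\frac{\sqrt3}2|A|^2$. Put $v=|\omega|$. Bochner's formula and the refined Kato inequality for the symmetric tensor $\nabla\omega$ give
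\[
\tfrac12\Delta v^2\ge(\tfrac43-\eps)|\nabla v|^2-C_\eps(\Div\omega)^2+\omega\cdot\nabla\Div\omega-\tfrac{\sqrt3}2|A|^2v^2 .
\]
Multiply by $v^{2\gamma-2}\eta^2$, regularizing $v$ as $(|\omega|^2+\tau)^{1/2}$ and letting $\tau\to0$ at the end. Integrate by parts on the left and in the third term on the right. Young's inequality gives
\[
\Big(\frac{2\gamma-\frac23}{\gamma^2}-C\eps\Big)\int|\nabla(v^\gamma\eta)|^2\le\frac{\sqrt3}2\int|A|^2v^{2\gamma}\eta^2+C_\eps\int v^{2\gamma}|\nabla\eta|^2+v^{2\gamma-2}(\Div\omega)^2\eta^2 .
\]
By \eqref{eq:34}, the curvature term is at most $\frac2{\sqrt3}\int|\nabla(v^\gamma\eta)|^2$. The fraction on the left equals $\frac43$ or $\frac{88}{75}$, and both exceed $\frac2{\sqrt3}$. Absorb the curvature term and use \eqref{eq:sob}.
\end{proof}

\begin{lem}\label{lem:bound}
Every closed connected two-sided hypersurface $S\subset M$ bounds a compact region of $M$.
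\end{lem}

\begin{proof}
Let $\alpha$ be the differential of a function that rises from $0$ to $1$ across a collar of $S$, extended by zero. Minimize $\int|\alpha-df|^2$ over the completion of $C_c^\infty(M)$ in the Dirichlet norm, which lies in $L^4$ by \eqref{eq:sob}. The form $\alpha-df\in L^2$ is closed and divergence free. It vanishes by Lemma \ref{lem:bochner} with $\gamma=1$.

So $f$ is locally constant outside the collar, with different values on its two sides. Hence $S$ separates $M$. A side on which $f\ne0$ has finite volume, and is compact by \eqref{eq:sobcons}.
\end{proof}

\section{Area growth of the sheets}\label{sec:area}

We need the spectral volume comparison theorem of \cite[Section 5]{CLMS} and \cite{AX}. Here $\Ric_{\min}$ denotes the least eigenvalue of the Ricci tensor.

\begin{thm}\label{thm:AX}
Let $S$ be a closed connected Riemannian $3$-manifold and $\lambda>0$. If $\int_S(2|\nabla\zeta|^2+\Ric_{\min}\zeta^2)\ge2\lambda\int_S\zeta^2$ for all $\zeta$, then $|S|\le2\pi^2\lambda^{-3/2}$.
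\end{thm}

\begin{prop}\label{prop:area}
For every sheet $M$, every $x\in\R^5$ and every $s\ge1$,
\begin{equation}\label{eq:area}
|M\cap B_s(x)|+\int_{\Omega\cap B_s(x)}\chi_M\le Cs^4,\qquad\int_{M\cap B_s(x)}q+\int_{\Omega\cap B_s(x)}|\nabla\chi_M|\le Cs^2 .
\end{equation}
\end{prop}

\begin{proof}
It suffices to bound $|M\cap B_s(x)|$. The other bounds then follow from bounded geometry, \eqref{eq:34} and \eqref{eq:gradchi}. Take $x=0$, and write $r$ for the Euclidean distance to $0$. Fix a compact connected $K\subset M$ and a large $R$ with $K\subset B_{R-1}$, such that $M$ is transversal to $\partial B_R$ and $\partial B_{e^{4\pi}R}$.

\medskip\noindent{\bf Step 1: a weight on $M$.}
By \eqref{eq:34} and \cite{FCS} there is $w>0$ with $\Delta w+\frac34|A|^2w=0$ on $M$. Set $W=\frac43\log w$ and $\Phi=W-\frac23\log r$. Then $-\Delta W=|A|^2+\frac34|\nabla W|^2$.

For an orthonormal frame $e_1,\dots,e_4$ of $M$, let $\mathcal R(e_1,e_2)$ be the sum of the sectional curvatures of all coordinate planes except that of $e_3,e_4$. This is the bi-Ricci curvature. By the Gauss equation,
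\[
\mathcal R(e_1,e_2)=\tfrac12(H_M^2-|A|^2)-A_{33}A_{44}+A_{34}^2\ge\tfrac12H_M^2-|A|^2 .
\]
Put $\sigma=|\nabla^Mr|^2\in[0,1]$. Then $\Delta\log r\ge(4-2\sigma)r^{-2}-|H_M|\sqrt{1-\sigma}\,r^{-1}$. Completing squares,
\[
\tfrac34|\nabla W|^2-\tfrac12|\nabla\Phi|^2\ge-\frac{2\sigma}{3r^2},\qquad\tfrac12H_M^2-\frac{2|H_M|\sqrt{1-\sigma}}{3r}\ge-\frac{2(1-\sigma)}{9r^2}.
\]
Adding these inequalities, we find
\begin{equation}\label{eq:positive}
\mathcal R-\Delta\Phi-\tfrac12|\nabla\Phi|^2\ge\frac{22-16\sigma}{9r^2}\ge\frac2{3r^2}.
\end{equation}

\medskip\noindent{\bf Step 2: a hypersurface enclosing $K$.}
For $R<r<e^{4\pi}R$ define
\[
h(r)=\frac1r\Big(1+\frac12\cot\frac{\log(r/R)}4\Big),\qquad\text{so that}\qquad-h'=\frac12h^2+\frac5{8r^2}.
\]
This function tends to $+\infty$ at the inner sphere and to $-\infty$ at the outer one. The part of $M$ between the spheres has compact closure. On it, minimize $\int_{\partial D}e^\Phi-\int_Dhe^\Phi$, with the second term renormalized by a reference set. The existence theorem for $\mu$-bubbles \cite[Section 3]{CL24} gives a smooth region $D^0$ with $M\cap\overline B_R\subset D^0\Subset B_{e^{4\pi}R}$, whose boundary satisfies \eqref{eq:second}.

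Let $S$ be a component of $\partial D^0$, with normal $\bn$ in $M$. For an orthonormal frame $e_1,e_2,e_3$ of $S$, the Gauss equation gives
\begin{align*}
|B|^2+\Ric^M(\bn,\bn)+\Ric^S(e_1,e_1)&=\mathcal R(\bn,e_1)+|B|^2+B_{11}(B_{22}+B_{33})-B_{12}^2-B_{13}^2\\
&\ge\mathcal R(\bn,e_1)+\tfrac12H_S^2 .
\end{align*}
Also $\frac12H_S^2+H_S\partial_\bn\Phi=\frac12h^2-\frac12(\partial_\bn\Phi)^2$. The integrand on the right of \eqref{eq:second} is at most $2|\nabla\zeta|^2+\frac12\zeta^2|\nabla^S\Phi|^2$. With \eqref{eq:positive} we obtain
\[
\int_S2|\nabla\zeta|^2+\Ric^S_{\min}\zeta^2\ge\int_S\Big(\frac2{3r^2}+\frac12h^2-|h'|\Big)\zeta^2=\int_S\frac{\zeta^2}{24r^2}.
\]
Theorem \ref{thm:AX} gives $|S|\le CR^3$.

A generic proper path from $K$ to infinity crosses $\partial D^0$ an odd number of times, and so crosses some component $S$ an odd number of times. By Lemma \ref{lem:bound}, this $S$ bounds a compact region $D$, which must contain $K$.

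\medskip\noindent{\bf Step 3: the enclosed volume.}
Fix a small $\rho<1$ such that all geodesic balls $D_\rho(y)$ satisfy a uniform relative isoperimetric inequality. Let
\[
U=\{y\in M:|D\cap D_\rho(y)|\ge\tfrac12|D_\rho(y)|\}.
\]
This set is compact, contains $K$, and has no relative boundary in $B_{R-1}$. For $y\in\partial U$ we have $|S\cap D_\rho(y)|\ge c$. So $\partial U$ is covered by $CR^3$ unit geodesic balls.

Testing \eqref{eq:34} with $\min\{1,(2-\dist_M(\cdot,U))_+\}$ and using \eqref{eq:bad}, we see that $\cX\cap U$ is also covered by $CR^3$ such balls. By \eqref{eq:supp}, $\int_\Omega|\nabla\chi_U|\le CR^3$. Now use \eqref{eq:T} with $X=\chi_U\,y/(R^2+|y|^2)^{1/2}$:
\begin{equation}\label{eq:top}
\int_\Omega\frac{3\chi_U}{(R^2+|y|^2)^{1/2}}\le2\int_\Omega|\nabla\chi_U|\le CR^3 .
\end{equation}

\medskip\noindent{\bf Step 4: smaller radii.}
Let $I(s)=I_{\chi_U}(0,s)$. By \eqref{eq:top}, $I\le C$ on $[R/4,2R]$. The local area bounds give $|U\cap B_{2s}|\le Cs^4I(6s)$ for $s\ge1$. By Lemma \ref{lem:mono} and \eqref{eq:gradchi},
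\[
I'(s)\ge-Cs^{-2}I(6s)\qquad\text{for }20\le s\le R/4 .
\]
So $\bar I=\sup_{[s_0,2R]}I$ satisfies $\bar I\le C+C\bar I/s_0$. For a large fixed $s_0$ this gives $\bar I\le C$. Therefore $|K\cap B_s|\le Cs^4$ for $1\le s\le R/4$. Since $M$ is connected, we may let $R\to\infty$ and then let $K$ exhaust $M$.
\end{proof}

\section{Blow-down of the sheets}\label{sec:blow}

A \emph{blow-down sequence} has the form $M_j=r_j^{-1}(M^j-x_j)$, where the $M^j$ are sheets, $x_j\in\R^5$ and $r_j\to\infty$. The first inequality of \eqref{eq:34}, the bounds \eqref{eq:sobcons} and Lemma \ref{lem:bochner} are scale invariant, so they hold on $M_j$. By \eqref{eq:area}, the area of $M_j$ and $\int|A|^2$ are bounded in every unit ball.

\subsection{Stationarity and splitting}

\begin{lem}\label{lem:stat}
Let $B$ be a ball and $K_j$ a union of components of $M_j\cap B$. A subsequence converges to a stationary integral varifold $V$ in $B$. If $U_j=x_j+r_j\overline K_j$, the rescalings of $r_j^{-4}\chi_{U_j}\cE\,dx$ converge in $B$ to $4\|V\|$.
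\end{lem}

\begin{proof}
The first variations are locally bounded, so Allard's compactness theorem gives an integral limit. Work in a compact subset of $B$, undo the scaling, and fix $\eps>0$.

By Lemma \ref{lem:model} and \eqref{eq:area}, outside $C_\eps r_j^2$ intrinsic balls of fixed radius, $(\Omega,u,\Sigma)$ is $\eps$-close in $C^2$ to a slab containing one hyperplane, in $\cB_{20}(x)$ for each $x\in U_j$. In that region $\spt\chi_{U_j}$ is fibred by segments normal to $U_j$ of length $2+O(\eps)$. On them $\chi_{U_j}=1$, $\cE=2+O(\eps)$ and $T=2(\mathrm{Id}-\bn\otimes\bn)+O(\eps)$, where $\bn$ is the normal of $\Sigma$. The exceptional balls carry mass $o(r_j^4)$.

This proves the last assertion. It also shows that, in rescaled variables, $\int\chi_{U_j}T:DX\to4\int\Div_VX\,d\|V\|$. By \eqref{eq:T} and \eqref{eq:gradchi}, the left side is $O(1/r_j)$. So $V$ is stationary.
\end{proof}

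A connected properly embedded hypersurface of a ball divides it into two connected \emph{sides}. If two such hypersurfaces are disjoint, one of the four intersections of their sides is empty. This property passes to $L^1$ limits of the sides, and we express it by saying that the limits \emph{do not cross}.

\begin{lem}\label{lem:split}
Suppose that $M_j\to V$ and that $V$ has only finitely many tangent directions. Let $K_j$ be a component of $M_j\cap B_1$ that meets $B_{1/2}$. Along a subsequence, $K_j$ converges in $B_1$ to a hyperplane with multiplicity one, and its sides converge to the sides of that hyperplane.
\end{lem}

\begin{proof}
Let $\mathcal N\subset\mathbb S^4$ be the finite set of unit normals of $V$. Choose a smooth $\Psi$ on $\mathbb S^4$ that equals a different integer in a neighbourhood of each point of $\mathcal N$. Put $g_j=\Psi(\bn)$ on $M_j$. Then $|\nabla g_j|\le C|A|$, and $\nabla g_j$ is supported on sets whose measure tends to zero locally. Hence $\nabla g_j\to0$ in $L^{5/4}_{\rm loc}$.

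Solve $f_j-\Delta f_j=g_j$ on $M_j$ by exhaustion, with $|f_j|\le\max|\Psi|$. Caccioppoli's inequality bounds $\nabla f_j$ in $L^2$ on every unit ball. Lemma \ref{lem:bochner} with $\gamma=1$ improves this to $L^4$, and then with $\gamma=\frac54$ to $L^5$. Testing the equation with $(f_j-g_j)e^{-|x|}$ gives
\[
\frac12\int_{M_j}\big((f_j-g_j)^2+|\nabla f_j|^2\big)e^{-|x|}\le\int_{M_j}|\nabla f_j||\nabla g_j|e^{-|x|}\longrightarrow0 .
\]
By interpolation, $\nabla f_j$ and $\dist(f_j,\mathbb Z)$ tend to zero in $L^{9/2}_{\rm loc}$. Apply \eqref{eq:sobcons} to $\dist(f_j,\mathbb Z)$ times a cutoff. It follows that $\dist(f_j,\mathbb Z)\to0$ uniformly on $M_j\cap B_1$.

On the connected set $K_j$, the function $f_j$ is therefore close to a single integer. Along a subsequence, $\bn$ converges in measure on $K_j$ to a single $e\in\mathcal N$.

Let $E_j$ be the side of $K_j$ into which $\bn$ points, and let $\mu$ be the limit of the area measures of $K_j$. By \eqref{eq:sobcons}, $\mu\ne0$. The limit $E$ of the $E_j$ satisfies $D\mathbf 1_E=e\,\mu$ in $B_1$. So $E$ is the trace of a half-space, and $\mu$ is the area measure of its boundary.
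\end{proof}

\subsection{Flatness at large scales}
Let $I_0=4\int_{\R^4}\varphi(|y|)\,dy$.

\begin{prop}\label{prop:flat}
As $r\to\infty$, uniformly over all sheets $M$ and $x\in M$, we have $I_{\chi_M}(x,r)\to I_0$, and the Hausdorff distance from $r^{-1}(M-x)\cap B_1$ to some equatorial disc tends to zero.
\end{prop}

\begin{proof}
Let $\cV$ be the family of limits of blow-down sequences. We verify the hypotheses of Lemma \ref{lem:cones} with $\lambda=\frac34$. By \eqref{eq:sobcons} and \eqref{eq:area}, the supports converge, and only boundedly many components of $M_j\cap B_\sigma$ meet $B_{\sigma/2}$.

For (c), Lemma \ref{lem:split} writes $V$, near a point of the edge, as a sum of hyperplanes. They contain the edge and do not cross, so they coincide.

For (a), suppose that $V=\lim M_j$ has a planar tangent cone at $0$ along radii $\sigma_i\to0$. By Lemma \ref{lem:stat}, the components of $M_j\cap B_{\sigma_i}$ that meet $B_{\sigma_i/2}$ converge along a subsequence to stationary integral varifolds $V_{i,l}$. Their sum equals $V$ in $B_{\sigma_i/2}$. By Lemma \ref{lem:split} and a diagonal argument, as $i\to\infty$ each $\sigma_i^{-1}V_{i,l}$ approaches the tangent plane with multiplicity one, and the limits of the sides approach half-balls. For large $i$, Allard's regularity theorem makes each $V_{i,l}$ a smooth minimal graph in $B_{\sigma_i/4}$. These graphs do not cross, so any two are disjoint or equal.

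Property (b) follows from \eqref{eq:34} and the lower semicontinuity of $\int|A|^2\zeta^2$ under varifold convergence \cite{Hut}.

Thus all cones in $\cV$ are planar. Given $M$, choose $r_j\to\infty$ so that $M/r_j$ converges to a cone. Let $U_j$ be the closure of the component of $M\cap B_{r_j}$ through a fixed point. By Lemmas \ref{lem:split} and \ref{lem:stat}, $I_{\chi_{U_j}}(x,r_j/4)\to I_0$ for each $x$. The sets $U_j$ exhaust $M$. So Lemma \ref{lem:mono}, \eqref{eq:gradchi} and \eqref{eq:area} give
\[
I_{\chi_M}(x,s)\le I_0+C/s\qquad\text{for all }x\text{ and all }s\ge20 .
\]
Consequently, a blow-down with $x_j\in M^j$ is a stationary integral varifold through $0$ whose density at infinity is at most one. It is a hyperplane with multiplicity one, and the proposition follows by compactness.
\end{proof}

\subsection{A common direction}

\begin{prop}\label{prop:direction}
There is a unit vector $e$ such that $|e\cdot(y-x)|\le C(1+|y-x|^{1/2})$ whenever $x$ and $y$ lie on the same sheet.
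\end{prop}

\begin{proof}
For $x\in M$, let $\beta(x,r)$ be the least $\eps$ such that $M\cap B_r(x)$ lies within distance $\eps r$ of an affine hyperplane. By Proposition \ref{prop:flat}, $\beta(x,r)\to0$ as $r\to\infty$. This limit, and each $o(\cdot)$ below, is uniform in $M$ and $x$.

\medskip\noindent{\bf Step 1: improvement of flatness.}
Put $\eps=\max\{\beta(x,r),r^{-1/2}\}$ and $\chi=\chi_M$. Choose an affine $\ell$ with $|\nabla\ell|=1$ and $|\ell|\le\eps r$ on $M\cap B_r(x)$. For large $r$, the functions $g_\pm=2\eps r\pm\ell$ take values in $[0,4\eps r]$ on $\spt\chi\cap B_{3r/4}(x)$. For $z\in M\cap B_{r/4}(x)$, Lemma \ref{lem:mono}, \eqref{eq:area} and Proposition \ref{prop:flat} give
\[
I_\chi(z,r/2;g_\pm)\ge I_\chi(z,r^{1/4};g_\pm)-C\int_{r^{1/4}}^{r/2}\frac{\eps r+s}{s^2}\,ds\ge I_0\,g_\pm(z)-o(\eps r).
\]
Define $\Xi(z)=I_0^{-1}I_\chi(z,r/2;\ell)$ for all $z\in B_{r/4}(x)$. The left side above equals $I_0(2\eps r\pm\Xi(z))+o(\eps r)$. Using both signs, we get
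\[
|\ell-\Xi|\le o(\eps r)\quad\text{on }M\cap B_{r/4}(x).
\]
Differentiating under the integral gives $|\nabla\Xi|\le C\eps$ and $|D^2\Xi|\le C\eps/r$. Subtract from $\ell$ the first-order Taylor polynomial of $\Xi$ at $x$. The resulting affine function has slope at least $\frac12$, and is bounded by $(C\tau^2+o(1))\eps r$ on $M\cap B_{\tau r}(x)$. For a small fixed $\tau$ and all $r\ge r_0$, this gives
\[
\beta(x,\tau r)\le\tfrac12\max\{\beta(x,r),r^{-1/2}\}.
\]
Iterating from arbitrarily large radii, where $\beta\le1$, we conclude that $\beta(x,r)\le r^{-1/2}$ for $r\ge r_0$.

\medskip\noindent{\bf Step 2: the limit normal.}
The set $M\cap B_r(x)$ is close to a disc. So the normals of the optimal hyperplanes at scales $r$ and $2r$ differ by at most $Cr^{-1/2}$, up to sign. They converge at this rate to a vector $e_M$, and the asserted inequality holds on $M$ with $e=e_M$. As $e_M^\perp$ is the limit of $M/r$, it does not depend on $x$.

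Distinct sheets are disjoint. By Lemma \ref{lem:split} their limit hyperplanes do not cross. Both pass through $0$, so they coincide.
\end{proof}

\section{Proofs of Theorem \ref{thm:main} and its corollary}\label{sec:end}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Adding variables preserves \eqref{eq:basic}, \eqref{eq:stab} and \eqref{eq:bdd}, so we may take $n=5$. Let $e$ be given by Proposition \ref{prop:direction}.

By Lemma \ref{lem:novoid}, every flat translation limit is a slab. By Lemma \ref{lem:model}(i), this slab contains a hyperplane that is a smooth limit of sheets. The inequality of Proposition \ref{prop:direction} passes to the hyperplane, so its normal is $\pm e$.

Hence $F_{e,\delta_0}(\nabla v)<0$ for every flat limit $v$. Proposition \ref{prop:criterion} gives $F_{e,\delta_0}(\nabla u)\le0$ in $\Omega$. By Proposition \ref{prop:F}(iii), $|\partial_eu|\ge\frac12$ in $\Omega$. Lemma \ref{lem:liouville} shows that $(\Omega,u)$ is a slab.
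\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:mono}]
By \eqref{eq:basic} and Hopf's lemma, $u_n$ is positive on $\Ob$. It solves the linearized problem, so $u$ is stable. By Theorem \ref{thm:energy} it suffices to prove \eqref{eq:growth}. We do this by the sliding argument of Ambrosio and Cabr\'e \cite{AC}.

Let $\eta$ cut off between $B_R$ and $B_{2R}$, and put $\eta^t=\eta(\cdot-te_n)$. Identity \eqref{eq:T} with $X=\eta^te_n$ gives
\[
\frac d{dt}\int_\Omega\cE\,\eta^t=-2\int_\Omega u_n\,\nabla u\cdot\nabla\eta^t .
\]
Since $\int u_n\,dx_n\le2$ on each vertical line, integration in $t$ yields
\begin{equation}\label{eq:slide}
|\Omega\cap B_R|\le CR^{n-1}+2|\Omega\cap B_{2R}(te_n)|\qquad\text{for all }t .
\end{equation}

Fix $R$ and let $t_j\to+\infty$. The set $\Omega\cap B_{2R}(t_je_n)$ is covered by a bounded number of intrinsic unit balls. Pass to a subsequence along which their centres give translation limits, which we view in the coordinates $x-t_je_n$. These limits are independent of $x_n$, and are nonconstant by Lemma \ref{lem:novoid}. They define stable pairs in $\R^{n-1}$, so they are slabs by the proof of Theorem \ref{thm:main}. Any two are equal or disjoint.

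Let $\{|a\cdot x-b|<1\}$ be one of them, with $v=a\cdot x-b$. By monotonicity, $u\equiv-1$ on $\{a\cdot x-b=-1\}$. So the connected set $\Omega$ lies in $\{a\cdot x-b>-1\}$. Two disjoint slabs with the same $a$ cannot both have this property. There are therefore at most two limit slabs, and $\limsup_j|\Omega\cap B_{2R}(t_je_n)|\le C(n)R^{n-1}$. Together with \eqref{eq:slide}, this proves \eqref{eq:growth}.
\end{proof}

\begin{thebibliography}{99}
\bibitem{All} W. K. Allard, \emph{On the first variation of a varifold}, Ann. of Math. 95 (1972).
\bibitem{AC} L. Ambrosio, X. Cabr\'e, \emph{Entire solutions of semilinear elliptic equations in $\R^3$ and a conjecture of De Giorgi}, J. Amer. Math. Soc. 13 (2000).
\bibitem{AX} G. Antonelli, K. Xu, \emph{New spectral Bishop--Gromov and Bonnet--Myers theorems and applications to isoperimetry}, arXiv:2405.08918.
\bibitem{Bel} C. Bellettini, \emph{Extensions of Schoen--Simon--Yau and Schoen--Simon theorems via iteration \`a la De Giorgi}, Invent. Math. 240 (2025).
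\bibitem{CC} L. Caffarelli, A. C\'ordoba, \emph{Uniform convergence of a singular perturbation problem}, Comm. Pure Appl. Math. 48 (1995).
\bibitem{CJK} L. Caffarelli, D. Jerison, C. Kenig, \emph{Global energy minimizers for free boundary problems and full regularity in three dimensions}, Contemp. Math. 350 (2004).
\bibitem{CSZ} H.-D. Cao, Y. Shen, S. Zhu, \emph{The structure of stable minimal hypersurfaces in $\R^{n+1}$}, Math. Res. Lett. 4 (1997).
\bibitem{CFFFS} H. Chan, X. Fern\'andez-Real, A. Figalli, E. Florit-Simon, J. Serra, \emph{Stable solutions of the Allen--Cahn equation in dimension three are one-dimensional}, arXiv:2609.30194.
\bibitem{CFFS} H. Chan, X. Fern\'andez-Real, A. Figalli, J. Serra, \emph{Global stable solutions to the free boundary Allen--Cahn and Bernoulli problems in 3D are one-dimensional}, arXiv:2503.21245.
\bibitem{CL23} O. Chodosh, C. Li, \emph{Stable anisotropic minimal hypersurfaces in $\R^4$}, Forum Math. Pi 11 (2023).
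\bibitem{CL24} O. Chodosh, C. Li, \emph{Generalized soap bubbles and the topology of manifolds with positive scalar curvature}, Ann. of Math. 199 (2024).
\bibitem{CL} O. Chodosh, C. Li, \emph{Stable minimal hypersurfaces in $\R^4$}, Acta Math. 233 (2024).
\bibitem{CLMS} O. Chodosh, C. Li, P. Minter, D. Stryker, \emph{Stable minimal hypersurfaces in $\R^5$}, arXiv:2401.01492.
\bibitem{DGS} G. De Philippis, C. Gasparetto, F. Schulze, \emph{A short proof of Allard's and Brakke's regularity theorems}, Int. Math. Res. Not. (2024).
\bibitem{FRS} X. Fern\'andez-Real, J. Serra, \emph{The stability conjecture for the Bernoulli problem in dimension four}, arXiv:2609.05669.
\bibitem{FCS} D. Fischer-Colbrie, R. Schoen, \emph{The structure of complete stable minimal surfaces in $3$-manifolds of non-negative scalar curvature}, Comm. Pure Appl. Math. 33 (1980).
\bibitem{FSS} E. Florit-Simon, J. Serra, \emph{On stable solutions to the Allen--Cahn equation with bounded energy density in $\R^4$}, arXiv:2509.02739.
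\bibitem{HLW} H. Hong, H. Li, G. Wang, \emph{The stable Bernstein theorem in $\R^7$}, arXiv:2609.15720.
\bibitem{Hut} J. Hutchinson, \emph{Second fundamental form for varifolds and the existence of surfaces minimising curvature}, Indiana Univ. Math. J. 35 (1986).
\bibitem{L1} Y. Liu, T. Luo, K. Wang, J. Wei, Y. Wei, K. Wu, \emph{Stable De Giorgi conjecture of the Allen--Cahn equation in $\R^3$}, arXiv:2609.21680.
\bibitem{L2} Y. Liu, T. Luo, K. Wang, J. Wei, Y. Wei, K. Wu, \emph{Sheeting property and rigidity for stable solutions to the Allen--Cahn equation}, arXiv:2610.08499.
\bibitem{LWW} Y. Liu, K. Wang, J. Wei, \emph{On a free boundary problem and minimal surfaces}, arXiv:1704.07869.
\bibitem{LZ} Z. Long, J. Zhou, \emph{Global rigidity and the Hessian energy identity for the one-phase Bernoulli problem}, arXiv:2611.22799.
\bibitem{Mag} F. Maggi, \emph{Sets of finite perimeter and geometric variational problems}, Cambridge University Press, 2012.
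\bibitem{Maz} L. Mazet, \emph{Stable minimal hypersurfaces in $\R^6$}, arXiv:2405.14676.
\bibitem{MS} J. Michael, L. Simon, \emph{Sobolev and mean-value inequalities on generalized submanifolds of $\R^n$}, Comm. Pure Appl. Math. 26 (1973).
\bibitem{OAI1} OpenAI, \emph{The critical dimension for one-phase Bernoulli minimizers}, preprint (2026), github.com/openai/math.
\bibitem{OAI2} OpenAI, \emph{A positive resolution of De Giorgi's conjecture in dimension eight}, preprint (2026), github.com/openai/math.
\bibitem{SS} R. Schoen, L. Simon, \emph{Regularity of stable minimal hypersurfaces}, Comm. Pure Appl. Math. 34 (1981).
\bibitem{SY} R. Schoen, S.-T. Yau, \emph{On the structure of manifolds with positive scalar curvature}, Manuscripta Math. 28 (1979).
\bibitem{Simon} L. Simon, \emph{Lectures on geometric measure theory}, Australian National University, 1983.
\bibitem{Simons} J. Simons, \emph{Minimal varieties in Riemannian manifolds}, Ann. of Math. 88 (1968).
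\bibitem{TW} Y. Tonegawa, N. Wickramasekera, \emph{Stable phase interfaces in the van der Waals--Cahn--Hilliard theory}, J. Reine Angew. Math. 668 (2012).
\bibitem{WZ} G. Wang, X. Zhang, \emph{Regularity of branched stable minimal immersed hypersurfaces}, arXiv:2607.29632.
\end{thebibliography}

\end{document}
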